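\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\ab}{\mathfrak a}
\newcommand{\h}{\mathfrak h}
\newcommand{\F}{\mathcal F}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\abn}{\mathrm{Abn}}

\begin{document}

\title[The sharp range of the Sard property]{The sharp range of the Sard property\\ in metabelian Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the abnormal set of a polarized Lie group has codimension at least $3$ whenever the Lie algebra has an abelian ideal of codimension at most $2$, for polarizations of every rank. This extends a theorem of Le Donne, Lerario, Nalon, Paddeu and Rizzi on rank $2$ polarizations of metabelian groups. We then show that the next cases fail: the abnormal set has non-empty interior in a metabelian stratified group of rank $3$, and in a $3$-step solvable stratified group of rank $2$.
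\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{polarized group} is a pair $(G,V)$, where $G$ is a connected Lie group and $V$ is a bracket-generating subspace of its Lie algebra $\g$. Its \emph{rank} is $\dim(V)$. A control $u\in L^1([0,1],V)$ determines a horizontal curve $\gamma_u$, which starts at the identity and solves $\dot\gamma_u=dL_{\gamma_u}u$. The \emph{end-point map} is
\[
\End\colon L^1([0,1],V)\to G,\qquad u\mapsto\gamma_u(1).
\]
Its critical points give the \emph{abnormal curves}, and its critical values form the \emph{abnormal set} $\abn(G,V)$. The \emph{Sard property} holds when this set is negligible, see \cite[Section~10.2]{Mon} and \cite[Problem~III]{Agr}.

The property is known for stratified groups of step $2$, for filiform groups, and for some groups of low rank and step \cite{LMOPV,BV,BNV}. For smooth distributions on manifolds it was disproved by Lerario, Rizzi and Tiberio \cite{LRT}, and an equiregular counterexample was then found by Wang and Zelenko \cite{WZ}. Both constructions use flat functions, so they do not apply to left-invariant distributions.

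The work closest to ours is by Le Donne, Lerario, Nalon, Paddeu and Rizzi \cite{LLNPR}. It deals with \emph{metabelian} groups, those for which $\g'=[\g,\g]$ is abelian. They prove that the abnormal set of such a group is $(\dim(G)-3)$-rectifiable when the rank is $2$. In higher rank, assuming $\dim(\g/\g')=2$, they obtain the same bound for the end-points of the abnormal curves that satisfy the Goh condition. Our first result contains both statements, and requires neither rank $2$ nor the Goh condition.

\begin{theorem}\label{thm:A}
Let $(G,V)$ be a polarized group of any rank, and assume that $\g$ has an abelian ideal of codimension at most $2$. Then $\abn(G,V)$ is contained in a countable union of $C^2$ submanifolds of dimension at most $\dim(G)-3$. In particular, it is $(\dim(G)-3)$-rectifiable and the Sard property holds.
\end{theorem}

The dimension bound is optimal by \cite[Proposition~1.2]{LLNPR}. One would like to go further, either to all metabelian groups or to all polarizations of rank $2$. Both extensions fail at the first opportunity. Below, stratified groups are polarized by their first layer.

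\begin{theorem}\label{thm:B}
There is a metabelian stratified group of rank $3$ whose abnormal set has non-empty interior.
\end{theorem}

\begin{theorem}\label{thm:C}
There is a stratified group of rank $2$ and step $18$ whose derived subgroup is $2$-step nilpotent and whose abnormal set has non-empty interior.
\end{theorem}

Thus, the Sard property holds for all $s$-step solvable groups of rank $2$ exactly when $s\le2$. Among metabelian groups, the threshold depends on the abelianization and not on the rank.

\begin{corollary}\label{cor}
Let $1\le d\le r$ be integers. The Sard property holds for all metabelian polarized groups of rank $r$ with $\dim(\g/\g')=d$ if and only if $d\le2$.
\end{corollary}

The proof of Theorem~\ref{thm:A} takes two ideas from \cite{LLNPR}: abnormal curves project to finite graphs, and integrals along the edges are definable in $\R_{\mathrm{an,exp}}$. Their count of parameters is not available in higher rank, because the curves with a given covector may reach a set of large dimension. We show instead that the pairs of end-points and covectors lie in countably many definable isotropic sets. A symplectic argument, using left and right translations together, then gives codimension $3$. For earlier uses of symplectic and subanalytic geometry in the Sard problem, see \cite{BFPR,BPR}.

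In Theorems~\ref{thm:B} and~\ref{thm:C} we concatenate infinitely many shrinking abnormal loops. This idea comes from \cite{LRT}, where it is modelled on Kupka's example \cite{Kup}, and it is combined with anisotropic rescalings in \cite{WZ}. Here the loops have to be produced by polynomials. Moreover, in a group the curves with a given covector stay in a proper analytic subset. We therefore need to determine which directions the loops miss, and to recover them by moving the covector.

\begin{remark}
The abnormal curves in our examples can be taken Lipschitz, so the choice of $L^1$ controls plays no role. We make no claim about their minimality, and we have not optimized the step or the dimension.
\end{remark}

\subsubsection*{\bf Structure of the paper}
Section~\ref{sec:prel} describes abnormal curves and proves the symplectic bound. Section~\ref{sec:tame} collects the tame geometry used for Theorem~\ref{thm:A}, and Section~\ref{sec:lemmas} contains two elementary lemmas used for Theorem~\ref{thm:B}. The three theorems are proved, independently of each other, in Section~\ref{sec:main}.

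\section{Preliminaries}\label{sec:prel}

\subsection{Abnormal covectors and a dimension bound}
Let $g=\gamma_u(1)$. The image of $d\End_u$ is the span of the spaces $dR_g\Ad_{\gamma_u(t)}V$, $t\in[0,1]$, see \cite[Section~2]{LMOPV}. In particular, it contains $dL_gV$ and $dR_gV$.

\begin{lemma}\label{lem:sympl}
Let $\Sigma\subseteq G$ be a non-empty $C^2$ submanifold, and let $g\mapsto p(g)\in T^*_gG\setminus\{0\}$ be a $C^2$ map on $\Sigma$. If $p(g)$ annihilates $T_g\Sigma$, $dL_gV$ and $dR_gV$ for every $g\in\Sigma$, then $\dim(\Sigma)\le\dim(G)-3$.
\end{lemma}

\begin{proof}
The tautological form of $T^*G$ vanishes on $\mathcal L=\{tp(g):t>0,\ g\in\Sigma\}$. Hence $\mathcal L$ is isotropic, of dimension $\dim(\Sigma)+1$. For $X\in\g$ and $p\in T_g^*G$, set $\ell_X(p)=p(dL_gX)$ and $r_X(p)=p(dR_gX)$. The Poisson brackets are
\[
\{\ell_X,\ell_Y\}=\pm\ell_{[X,Y]},\qquad\{r_X,r_Y\}=\mp r_{[X,Y]},\qquad\{\ell_X,r_Y\}=0.
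\]
The subspace $\{X:\ell_X|_{\mathcal L}\equiv0\}$ is proper and contains $V$, so it is not a subalgebra. After shrinking $\mathcal L$, we find $X,Y$ such that $\ell_X=\ell_Y=0$ and $\ell_{[X,Y]}\ne0$ on $\mathcal L$. Shrinking again, we find in the same way $X',Y'$ such that $r_{X'}=r_{Y'}=0$ and $r_{[X',Y']}\neq0$ on $\mathcal L$. The Hamiltonian vectors of $\ell_X,\ell_Y,r_{X'},r_{Y'}$ span a $4$-dimensional symplectic subspace that is skew-orthogonal to $T\mathcal L$. So $T\mathcal L$ is isotropic in a symplectic space of dimension $2\dim(G)-4$, and $\dim(\mathcal L)\le\dim(G)-2$.
\end{proof}

\subsection{Coordinates adapted to an abelian ideal}\label{sec:coord}
Let $G$ be solvable and simply connected, and let $\ab$ be an abelian ideal of codimension $d$ such that $V+\ab=\g$. Then $\exp(\ab)$ is a closed vector subgroup. Coordinates of the second kind identify the quotient with $\R^d$ and give an analytic section $\mathsf s\colon\R^d\to G$ through the identity, see \cite{HN}. We use the coordinates $(a,q)\mapsto\exp(a)\mathsf s(q)$, with $(a,q)\in\ab\times\R^d$.

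Write $V=B\oplus W$, where $W=V\cap\ab$. The left-invariant distribution induced by $B$ is the kernel of $da-\alpha$, for an analytic $\ab$-valued $1$-form $\alpha$ on $\R^d$. Set $M(q)=\Ad_{\mathsf s(q)}|_W$. Horizontal curves are the solutions of
\[
\dot a=\alpha(\dot q)+M(q)w,
\]
with $q$ absolutely continuous and $w\in L^1([0,1],W)$. For a variation through horizontal curves, an integration by parts gives
\begin{equation}\label{eq:var}
\Big[\delta a-\alpha(\delta q)\Big]_0^1=\int_0^1\big(d\alpha(\delta q,\dot q)+dM(\delta q)w+M(q)\delta w\big)\,dt .
\end{equation}
Hence a horizontal curve is abnormal if and only if, for some $\mu\in\ab^*\setminus\{0\}$,
\begin{equation}\label{eq:abn}
\mu M(q)=0\quad\text{and}\quad\mu\,d\alpha(\cdot,\dot q)+\mu\,dM(\cdot)w=0\qquad\text{almost everywhere.}
\end{equation}
In this case, the covector $\mu(da-\alpha)$ annihilates the image of $d\End_u$. Note that $\mu M$ and $\mu\,d\alpha$ cannot both vanish identically on $\R^d$. Otherwise, $\mu(da-\alpha)$ would be a closed nowhere-zero form annihilating a bracket-generating distribution.

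\section{Tame geometry and isotropic sets}\label{sec:tame}

\emph{Definable} means definable in the o-minimal structure $\R_{\mathrm{an,exp}}$. We use $C^k$ cell decomposition, definable choice and Whitney stratifications, both in this structure and for globally subanalytic sets, see \cite[Section~4]{DM}. As in \cite{LLNPR}, we need the following consequence of \cite[Theorem~1.3]{CM}.

\begin{theorem}[Cluckers--Miller]\label{thm:CM}
If $f\colon S\times\R\to\R$ is globally subanalytic and $f(x,\cdot)$ is integrable for every $x\in S$, then $x\mapsto\int f(x,s)\,ds$ is definable.
\end{theorem}

In the setting of Section~\ref{sec:coord}, let $\mathbb S$ be the unit sphere of $\ab^*$. A \emph{move} is a point $(\mu,q_0,q_1,a)\in\mathbb S\times\R^d\times\R^d\times\ab$. Moves are composed by the rule
\[
(\mu,q_0,q_1,a)*(\mu,q_1,q_2,a')=(\mu,q_0,q_2,a+a').
\]

\begin{definition}
A definable set of moves is \emph{isotropic} if the $1$-form
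\[
\Theta=\mu\big(da-\alpha_{q_1}(dq_1)+\alpha_{q_0}(dq_0)\big)
\]
vanishes along every definable $C^1$ curve contained in it.
\end{definition}

The statement on closures below is classical for subanalytic sets, see \cite[Chapter~VIII]{KS}.

\begin{lemma}\label{lem:iso}
If $S$ and $S'$ are isotropic, then so are $S\cup S'$, $S*S'$ and $\overline S$.
\end{lemma}

\begin{proof}
By continuity, it is enough to test a curve outside finitely many times. This settles the union. By definable choice, a definable curve in $S*S'$ is piecewise a composition of definable $C^1$ curves in $S$ and $S'$, and $\Theta$ is additive under composition. Finally, take a Whitney stratification of $\overline S$ compatible with $S$. The form $\Theta$ vanishes on the strata contained in $S$, and then on all strata by Whitney's condition (a). A definable curve in $\overline S$ is piecewise contained in a stratum.
\end{proof}

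\section{Digit expansions and short arcs}\label{sec:lemmas}

\begin{lemma}\label{lem:digits}
Let $E$ be a finite-dimensional vector space, $I$ a finite set, and $v_{i,m}\in E$ for $i\in I$ and all large integers $m$. Assume that for every non-zero $\mu\in E^*$ there is $e(\mu)>0$ such that $m^{e(\mu)}(\mu(v_{i,m}))_{i\in I}$ has a non-zero limit $L(\mu)\in\R^I$ as $m\to\infty$. Then every $v\in E$ is a sum $\sum_\nu\pm v_{i_\nu,m_\nu}$ with $\sum_\nu1/m_\nu<\infty$.
\end{lemma}

\begin{proof}
The sets $\{\mu:e(\mu)\ge e\}\cup\{0\}$ form a flag of subspaces. Choose a basis $(\mu_l)$ adapted to it, so that the vectors $L(\mu_l)$ with a common exponent are linearly independent. Use the $\mu_l$ as coordinates on $E$, and set $\Delta=\mathrm{diag}(2^{e(\mu_l)})$. For $i\in I$ and a positive integer $b$,
\[
\lim_{j\to\infty}\Delta^jv_{i,2^jb}=\big(b^{-e(\mu_l)}L_i(\mu_l)\big)_l .
\]
These limits span $E$, since distinct powers of $b$ are linearly independent functions. Fix $\dim(E)$ pairs $(i,b)$ whose limits form a basis. By rounding coordinates, we find $c$ and $j_0$ with the following property. For $v\in E$ and $j\ge j_0$, there is an integer combination $v'$ of the chosen vectors $v_{i,2^jb}$, with coefficients bounded by $c(1+|\Delta^jv|)$, such that $|\Delta^j(v-v')|\le c$.

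Apply this to $v$ with $j=j_0$, to the remainder with $j=j_0+1$, and so on. The remainders tend to zero and the coefficients stay bounded, which proves the claim.
\end{proof}

\begin{lemma}\label{lem:short}
Let $U,U'$ be finite-dimensional spaces of continuous functions on $(0,\tau_0)$, with $\dim(U)<\dim(U')$. Assume that each non-zero element is asymptotic at $0$ to a non-zero multiple of some $t^e$, with $e>-1$ in $U$ and $e\ge0$ in $U'$. Then, for all small $\tau>0$, the only pair $(f,c)\in U\times\R$ such that
\[
\int_0^\tau fg\,dt+c\,g(\tau)=0\qquad\text{for every }g\in U'
\]
is $(0,0)$.
\end{lemma}

\begin{proof}
Let $N=\dim(U)$. Choose a basis $f_i\sim t^{a_i}$ of $U$ and elements $g_j\sim t^{b_j}$ of $U'$, $0\le j\le N$, with distinct exponents in each family. After rescaling rows and columns by powers of $\tau$, the matrix of the linear system converges to the matrix with rows $(1)_j$ and $(1/(a_i+b_j+1))_j$. This matrix is invertible, because a non-trivial rational function $c+\sum_ic_i/(a_i+b+1)$ of $b$ has at most $N$ zeros.
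\end{proof}

\section{Main results}\label{sec:main}

\subsection{Proof of Theorem~\ref{thm:A}}
The universal covering map is a local diffeomorphism that sends the abnormal set onto the abnormal set. So we may assume that $G$ is simply connected. Let $\ab$ be an abelian ideal of codimension $d\le2$. Then $\g$ is solvable, and $V+\ab=\g$ because every subspace of $\g/\ab$ is a subalgebra. We use the notation of Sections~\ref{sec:coord} and~\ref{sec:tame}. Fix an integer $r\ge1$, and let $\mathbb B\subseteq\R^d$ be the closed ball of radius $r$ about $0$.

\medskip\noindent\textbf{Step 1: An isotropic set of moves.}
For $\mu\in\mathbb S$, let $Z^\mu\subseteq\mathbb B$ be the zero set of $\mu M$ if $\mu M\not\equiv0$, and the zero set of $\mu\,d\alpha$ otherwise. This is a globally subanalytic family of compact sets of dimension at most $1$, and $\mu M=0$ on $Z^\mu$.

Cell decomposition gives finitely many cells $S_i\subseteq\mathbb S$ and globally subanalytic $C^2$ maps $\sigma_i\colon S_i\times(0,1)\to\mathbb B$ with the following property. For each $\mu$, the curves $\sigma_i(\mu,\cdot)$ with $\mu\in S_i$ are disjoint embedded arcs in $Z^\mu$, and they cover $Z^\mu$ up to a finite set. At the point $\sigma_i(\mu,s)$, consider the equation
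\[
\mu\,d\alpha(\cdot,\partial_s\sigma_i)+\mu\,dM(\cdot)w=0,\qquad w\in W.
\]
After a further decomposition, each index $i$ is of one of two kinds. Either the equation has no solution for any $(\mu,s)$, or it is always solvable and its solution $\varpi_i(\mu,s)$ of least Euclidean norm is $C^1$. In the second case, we call $i$ \emph{active}. Let $\mathcal E$ be the set of moves
\[
\Big(\mu,\ \sigma_i(\mu,s_0),\ \sigma_i(\mu,s_1),\ \int_{s_0}^{s_1}\big(\alpha(\partial_s\sigma_i)+M(\sigma_i)\varpi_i\big)\,ds\Big),
\]
with $i$ active, $\mu\in S_i$ and $s_0,s_1\in(0,1)$. It is definable by Theorem~\ref{thm:CM}. A definable curve in $\mathcal E$ comes piecewise from a $C^1$ curve of parameters $(\mu,s_0,s_1)$, hence from a family of solutions of \eqref{eq:abn}. By \eqref{eq:var}, the set $\mathcal E$ is isotropic.

Next, set $W^\mu_q=\{w\in W:\mu\,dM_q(\cdot)w=0\}$ and
\[
\mathcal V=\{(\mu,q,q,M(q)w):\mu\in\mathbb S,\ q\in\mathbb B,\ \mu M(q)=0,\ w\in W_q^\mu\}.
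\]
On $\mathcal V$ we have $\Theta=\mu\,dM(dq)w+\mu M\,dw=0$. By Lemma~\ref{lem:iso}, the set $\mathcal M=\overline{\mathcal E}\cup\mathcal V$ and all its powers $\mathcal M^{*j}$ are isotropic.

\medskip\noindent\textbf{Step 2: Finitely many moves suffice.}
Let $(a,q)$ be a horizontal curve from the identity that satisfies \eqref{eq:abn} with $\mu\in\mathbb S$, and such that $q$ stays in $\mathbb B$. We claim that $(\mu,0,q(1),a(1))\in\mathcal M^{*j}$ for some $j$.

If $q$ is constant, this move is in $\mathcal V$. Assume that $q$ is not constant. By connectedness, $q$ cannot meet a set whose preimage is open and on whose preimage $\dot q=0$ almost everywhere. It follows that $q$ stays in $Z^\mu$. This is clear if $\mu M\not\equiv0$; otherwise $d=2$, and \eqref{eq:abn} forces $\dot q=0$ outside $Z^\mu$. By adding finitely many vertices, we make $Z^\mu$ a finite graph whose open edges are subarcs of the $\sigma_i(\mu,\cdot)$ and have two distinct ends. By the same observation, $q$ only meets active edges.

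While $q$ is in an open edge, write $q=\sigma_i(\mu,s)$ and set $w_0=\varpi_i(\mu,s)\dot s$. At the other times, where $\dot q=0$ almost everywhere, set $w_0=0$. By minimality, $|w_0|\le|w|$, so $w_0$ is integrable. Moreover, $w(t)-w_0(t)\in W^\mu_{q(t)}$ almost everywhere. An integral lies in the span of the values of the integrand, so
\[
\int_0^1M(q)(w-w_0)\,dt=\sum_{l=1}^NM(q(t_l))w_l,\qquad w_l\in W^\mu_{q(t_l)},
\]
for finitely many times $t_l$. Each summand gives a move in $\mathcal V$. Set $f=\alpha(\dot q)+M(q)w_0$. It remains to prove that, for $t'<t''$, the move $(\mu,q(t'),q(t''),\int_{t'}^{t''}f)$ is a finite composition of moves in $\mathcal M$. By uniform continuity, we may assume that $q([t',t''])$ contains at most one vertex.

If the interior of a time interval is mapped into an open edge, then its move is in $\overline{\mathcal E}$, by a change of variables and a passage to the limit. If, in addition, both ends are mapped to the same vertex, then the integral of $f$ over the interval is zero. Indeed, the interval is exhausted by subintervals at whose ends $s$ takes equal values. Since $f$ is integrable, its integral between the first and the last visit to the vertex is therefore zero. At most two intervals are left, and their moves are in $\overline{\mathcal E}$. The claim follows.

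\medskip\noindent\textbf{Step 3: The dimension bound.}
Let $\mathcal A_{r,j}$ be the set of triples $(\mu,a,q)$ such that $|a|\le r$, $(\mu,0,q,a)\in\mathcal M^{*j}$, and the covector $\mu(da-\alpha)$ at $g=(a,q)$ annihilates $dL_gV$ and $dR_gV$. It is definable, since the last conditions are analytic and the variables are bounded. By Step~2, the projections to $G$ of the countably many sets $\mathcal A_{r,j}$ cover $\abn(G,V)$.

Each projection is a finite union of $C^2$ cells $\Sigma$ on which $\mu$ has a definable $C^2$ selection. By isotropy, $\mu(da-\alpha)$ annihilates $T\Sigma$. Lemma~\ref{lem:sympl} gives $\dim(\Sigma)\le\dim(G)-3$.\qed

\subsection{Proof of Theorem~\ref{thm:B}}
We use coordinates $q=(x,y,z)$ on $\R^3$, and we give $x$ weight $3$ and $y$ weight $5$. Let $\Pol_e\subseteq\R[x,y]$ be the space of weighted homogeneous polynomials of weight $e$, and let $\Pol_{\le e}=\bigoplus_{i\le e}\Pol_i$. Fix a large integer $n\equiv1\pmod4$, with $n\ge\dim(\Pol_{\le60})$, and set
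\[
k=15n+8,\qquad\kappa=k-52 .
\]
Then $k$ is odd, $\kappa\ge9$ and $\kappa\equiv1\pmod3$. The space $\Pol_{60}$ consists of the quartic forms in $(x^5,y^3)$ and has dimension $5$. The space $\Pol_k$ consists of the products of $xy$ with forms of degree $n$ in $(x^5,y^3)$, and has dimension $n+1$. Cube roots are always real.

\medskip\noindent\textbf{Step 1: The group.}
Consider the space of closed $2$-forms $\F=\F_0\oplus\F_1\oplus\F_2$, where
\begin{align*}
\F_0&=\{D\,dx\wedge dy+dh\wedge d(z^3):D\in\Pol_{\le k+1},\ h\in\Pol_{\le60}\},\\
\F_j&=\{dh\wedge d(z^j):h\in\Pol_{\le60}\},\qquad j=1,2 .
\end{align*}
It is invariant under translations and Euclidean dilations. Set $V=\R^3$ and $\g=V\oplus\F^*$, with
\[
[X,Y](\mu)=\mu_0(X,Y),\qquad[X,a](\mu)=a(\partial_X\mu),\qquad[a,a']=0,
\]
for $X,Y\in V$, $a,a'\in\F^*$ and $\mu\in\F$. The Jacobi identity holds because the forms are closed and derivatives commute. Iterated brackets of elements of $V$ give the Taylor coefficients of $\mu$ at $0$. Thus $\g$ is metabelian and stratified of rank $3$. Let $G$ be its simply connected group.

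We use Section~\ref{sec:coord} with $\ab=\F^*$, $W=0$ and $\mathsf s=\exp$. Cartan's formula gives $d\alpha_q(X,Y)=e^{\ad_q}[X,Y]$, that is, $\mu\,d\alpha=\mu$. Given $\omega\in\F\setminus\{0\}$, we call a curve in $\R^3$ \emph{characteristic} for $\omega$ if $\omega(\cdot,\dot q)=0$ almost everywhere. By \eqref{eq:abn}, characteristic curves from $0$ lift to abnormal curves. The lift of a loop based at $0$ ends at $(a,0)$, where $a(\mu)$ is the integral along the loop of any primitive of $\mu$. We call $a$ the \emph{holonomy} of the loop. Holonomies add under concatenation.

\medskip\noindent\textbf{Step 2: Admissible pairs.}
Let $H\in\Pol_{60}$ be positive outside the origin. Parametrize the oval $\{H=1\}$ by the trajectory $\phi(t)$ of the field $(-H_y,H_x)$ that starts on the positive $y$-axis, and let $T$ be its period. For a polynomial $P$, we write $P(t)$ for $P(\phi(t))$. Since $\phi(t+T/2)=-\phi(t)$, polynomials of odd weight are \emph{antiperiodic}, meaning that $P(t+T/2)=-P(t)$.

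\begin{lemma}\label{lem:zeros}
Let $e\le k+1$, and let $P\in\Pol_e\setminus\{0\}$ have at least $2n+4$ zeros on the oval. Then $e=k$, there are exactly $2n+4$ zeros, they are simple, and four of them lie on the axes.
\end{lemma}

\begin{proof}
Each antipodal pair of zeros gives a factor $x$, $y$ or $y^3-bx^5$, with $b\ne0$. A product of $n+2$ distinct such factors has weight $k$ if it contains both $x$ and $y$, and weight at least $k+10$ otherwise. As $\Pol_1=0$, the polynomial $P$ is a constant multiple of a product of the first type.
\end{proof}

Set $\Phi_j(s)=\int_0^sr^{j/3}\,dr$. Given $C_0\in\Pol_k$, let $p$ be the antiperiodic primitive of $C_0(t)$. We call the pair $(H,C_0)$ \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $C_0$ has $2n+4$ zeros on the oval, at times $0=t_0<\dots<t_{2n+4}=T$;
\item[(A2)] for $j=1,2$ and every $h\in\Pol_{\le60}\setminus(\R+\R H)$, the numbers
\[
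J^j_i(h)=\int_0^T\Phi_j\big(p(t)-p(t_i)\big)\,h'(t)\,dt
\]
are not all equal as $i$ varies.
\end{enumerate}
Admissibility is an open condition, since the zeros are simple and (A2) is a maximal rank condition. By (A2), an element of $\Pol_{\le60}$ that is constant on the oval belongs to $\R+\R H$.

\begin{lemma}\label{lem:exist}
If $n$ is large enough, there is an admissible pair with $H=x^{20}+y^{12}$.
\end{lemma}

\begin{proof}
By Eisenstein's criterion, $H-1$ is irreducible. So the elements of $\Pol_{\le60}$ that are constant on the oval are those of $\R+\R H$. Let $U=\Pol_{\le60}/(\R+\R H)$. Cut the oval into finitely many arcs, symmetrically with respect to the origin, so that the increments $\Delta_lh$ along the arcs determine $h\in U$. Let $p_*$ be an antiperiodic step function taking distinct values $b_l$ on these arcs. Then
\[
\int_0^T\Phi_j(p_*-s)\,h'\,dt=\sum_l\Phi_j(b_l-s)\,\Delta_lh .
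\]
The function $\Phi_j''$ blows up at $0$ and only there. Hence, for $h\ne0$ in $U$, this sum is not constant for $s\in(\min b_l,\max b_l)$. As $U$ is finite-dimensional, there are finitely many levels $s_1,\dots,s_N$ in this interval on which the sum is non-constant, for every $h\neq0$ and $j=1,2$. This property persists under small perturbations of the levels and small $L^2$ perturbations of $p_*$.

Write $u=x^5$ and $v=y^3$, so that $u^4+v^4=1$ on the oval. By the Stone--Weierstrass theorem, the forms in $(u,v)$ of degree divisible by $4$ are dense among the continuous functions of period $T/2$. Writing $f=u(u^3f)+v(v^3f)$, we see that the forms of degree $\equiv1\pmod4$ are dense among antiperiodic continuous functions. Their products with $xy$ are dense among antiperiodic $L^1$ functions. So there is such a form $R_0$, of degree $n_0$, for which the antiperiodic primitive $p_0$ of $xyR_0$ is as close to $p_*$ in $L^2$ as we wish. Being continuous, $p_0$ then takes all the values $s_1,\dots,s_N$.

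Let $\Upsilon=u^2-v^2+\sqrt{-2}\,uv$. On the oval, it has modulus $1$ and winding number $2$. Take $\Lambda$ larger than the maximum of $|R_0|$ on the oval, and set
\[
C_0=xy\Big(R_0H^{(n-n_0)/4}+\Lambda\,\mathrm{Re}\big((1+\sqrt{-1})(u+\sqrt{-1}\,v)\Upsilon^{(n-1)/2}\big)\Big).
\]
The function whose real part is taken has modulus at least $1$ and winding number $n$, and its real part is $\pm1$ on the axes. So the factor multiplying $xy$ has $2n$ zeros off the axes, which gives (A1). The argument of $\Upsilon$ is analytic and non-constant. Hence, as $n\to\infty$, these zeros become dense, and $p\to p_0$ uniformly by the Riemann--Lebesgue lemma. Thus each level $s_1,\dots,s_N$ is approximated by some $p(t_i)$, and (A2) follows.
\end{proof}

\noindent\textbf{Step 3: Small characteristic loops.}
Given an admissible pair, set $C_1=x^{5n+3}\in\Pol_{k+1}$, $C=C_0+C_1$, and
\[
\omega=C\,dx\wedge dy-dH\wedge d(z^3)\in\F .
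\]
Use the coordinates $(x,y)=(\rho^3\phi_1(t),\rho^5\phi_2(t))$. Then $H=\rho^{60}$, $dx\wedge dy=60\rho^7d\rho\wedge dt$, and
\[
\omega=dH\wedge\big(\rho^\kappa c(\rho,t)\,dt-d(z^3)\big),\qquad c(\rho,t)=C_0(t)+\rho C_1(t).
\]
We use two kinds of characteristic curves. The first are the curves in $\{z=C=0\}$, where $\omega$ vanishes. The second are the \emph{spirals}, on which $\rho$ is constant and $d(z^3)=\rho^\kappa c\,dt$. Spirals are absolutely continuous, because $z$ is piecewise monotone and is smooth outside a discrete set.

For small $\rho$, the zeros of $c(\rho,\cdot)$ are analytic functions $t_i(\rho)$ with $t_i(0)=t_i$. For $0\le i<2n+4$, set
\[
A=\int_0^TC_1\,dt>0,\qquad B_i(\rho)=\int_{t_i(\rho)}^{t_{i+1}(\rho)}c\,dt,\qquad N_i(\rho)=-\frac{B_i(\rho)}{\rho A}.
\]
Here $\sum_iB_i=\rho A$ and $B_i(0)=p(t_{i+1})-p(t_i)\ne0$. For every large integer $m$, the equation $|N_i(\rho)|=m$ has a solution $\rho\sim|B_i(0)|/(Am)$. For this $\rho$, the spiral that leaves $\{z=0\}$ at time $t_i(\rho)$ is again at $z=0$ at time $t_{i+1}(\rho)+N_i(\rho)T$.

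We obtain a characteristic loop: go out from the origin along the curve $t=t_i(\cdot)$ in $\{z=0\}$, follow the spiral, and return along $t=t_{i+1}(\cdot)$. On the spiral, $z=O(\rho^{\kappa/3})$, and $z$ has boundedly many monotonicity intervals per turn. So each turn has length $O(\rho^3)$, and the loop has length $O(m^{-2})$. Let $v_{i,m}\in\F^*$ be its holonomy.

For $\mu=D\,dx\wedge dy+dh\wedge d(z^3)\in\F_0$, with $h(0)=0$, Stokes' theorem gives $v_{i,m}(\mu)=\Pi_i(\rho)(\mu)$, where
\[
\Pi_i=I_i+N_i\sum_lI_l,\qquad
I_i(\rho)(\mu)=\int_{\Sigma_i(\rho)}D\,dx\wedge dy+\rho^\kappa\int_{t_i(\rho)}^{t_{i+1}(\rho)}h\,c\,dt .
\]
Here $\Sigma_i(\rho)$ is the sector of $\{H\le\rho^{60}\}$ between the two zero curves, and $h$ is evaluated on its outer arc. The maps $\Pi_i$ are analytic on an interval $|\rho|<\rho_0$ and vanish at $0$. Locally in the admissible pair, $\rho_0$ is uniform and $\Pi_i$ is jointly analytic. Define
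\begin{gather*}
K_0=\{\mu\in\F_0:\Pi_i(\cdot)(\mu)\equiv0\text{ for all }i\},\\
K=K_0\oplus\R\,dH\wedge dz\oplus\R\,dH\wedge d(z^2).
\end{gather*}

\begin{lemma}\label{lem:hol}
Every element of $K^\perp$ is the holonomy of a loop that is characteristic for $\omega$.
\end{lemma}

\begin{proof}
Let $j\in\{1,2\}$ and $h\in\Pol_e$, with $e\le60$. A primitive of $dh\wedge d(z^j)$ is $-z^jdh$, so only the spiral contributes to the holonomy. For $h=H$ the contribution is zero, and hence $v_{i,m}\in K^\perp$. For $t\in[0,T]$, the spiral satisfies
\[
z^3(t+lT)=\rho^\kappa\big(p(t)-p(t_i)+l\rho A+O(\rho)\big),
\]
where $l\rho A$ runs from $0$ to $-B_i(\rho)$ as $l$ runs from $0$ to $N_i(\rho)$. The sum over the turns is thus a Riemann sum of mesh $\rho A$, and
\[
v_{i,m}\big(dh\wedge d(z^j)\big)=-A^{-1}\rho^{\,e-1+j\kappa/3}\big(J^j_{i+1}(h)-J^j_i(h)+o(1)\big).
\]
By (A2), for every $\mu\in\F_j\setminus K$ the vector $(v_{i,m}(\mu))_i$ is asymptotic to $m^{-s}$ times a non-zero vector, for some positive $s\in j/3+\mathbb Z$. The same holds for $j=0$, by analyticity of the $\Pi_i$. The exponents for $j=0,1,2$ are distinct modulo $\mathbb Z$, so the leading terms of the three components of a form cannot cancel. Therefore Lemma~\ref{lem:digits} applies to $E=K^\perp$. The loops that it selects have summable lengths, and we concatenate them.
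\end{proof}

\noindent\textbf{Step 4: The directions missed by the loops.}
Set $\widetilde C=(k+8)C_0+(k+9)C_1$.

\begin{lemma}\label{lem:K}
We have $dH\wedge d(z^3)\in K_0$. Moreover, for $D\in\Pol_{\le k+1}$, we have $D\,dx\wedge dy\in K_0$ if and only if $D\in\R\widetilde C$.
\end{lemma}

\begin{proof}
A form is in $K_0$ exactly when the ratio $I_i/B_i$ does not depend on $i$. This ratio is $\rho^{\kappa+60}$ for $dH\wedge d(z^3)$, and it is $60\rho^{k+8}$ for $\widetilde C\,dx\wedge dy=d(60\rho^{k+8}c\,dt)$.

Conversely, let $D\,dx\wedge dy\in K_0$ be non-zero, and let $D_e\in\Pol_e$ be the lowest non-zero component of $D$. Letting $\rho\to0$ in $\rho^{-e-8}I_i/B_i$, we find $b\in\R$ such that
\[
\int_{t_i}^{t_{i+1}}(D_e-bC_0)\,dt=0\qquad\text{for every }i.
\]
The open arcs $(t_i,t_{i+1})$ avoid the axes. If $b=0$, then $D_e$ has a zero in each of them, against Lemma~\ref{lem:zeros}. So $b\ne0$, and the integrals of $D_e$ over the arcs alternate in sign. By Lemma~\ref{lem:zeros}, $e=k$. Now $D_k-bC_0\in\Pol_k$ has a zero in each open arc, so $D_k=bC_0$. Subtracting from $D$ a multiple of $\widetilde C$, we get an element of $K_0$ with no component of weight at most $k$. By what we have just shown, it is zero.
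\end{proof}

\noindent\textbf{Step 5: Moving the covector.}
For an admissible pair and a small $\tau>0$, follow the $y$-axis from the origin to $(\phi(0),0)$, and then the spiral
\[
(x,y)=\phi(t),\qquad z^3=\int_0^tC,\qquad 0\le t\le\tau .
\]
This curve is characteristic, since $x$ divides $C$. Let $\Psi(H,C_0,\tau)\in G$ be the end-point of its lift. As $C(t)$ has a simple zero at $0$, the substitution $t=s^3$ makes the spiral analytic in $s$ and in the parameters. So $\Psi$ is smooth and \eqref{eq:var} applies.

Fix an admissible pair. The annihilator of $K_0$ in $\F_0^*$ is spanned by finitely many of the functionals $\Pi_i(\rho)$. Hence there are smooth maps $a_l(H,C_0)$, defined near the fixed pair, that take values in the corresponding space $K^\perp$ and span it at the fixed pair. By Lemma~\ref{lem:hol}, the map
\[
\Xi(H,C_0,\tau,\xi)=\exp\Big(\sum_l\xi_la_l(H,C_0)\Big)\,\Psi(H,C_0,\tau)
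\]
takes values in $\abn(G,V)$. It suffices to show that $d\Xi$ is onto at the fixed pair, for $\xi=0$ and $\tau$ small.

Suppose that a covector annihilates the image of $d\Xi$. Write it as
\[
\mu(da-\alpha)+\eta,\qquad\mu\in\F,\quad\eta=\eta_1\,dH+\eta_2\,dt+\eta_3\,d(z^3),
\]
using the coordinates of the fixed pair. This is possible because $z\ne0$ at the end of the spiral. Varying $\xi$, we get $\mu\in K$. Thus
\[
\mu=D\,dx\wedge dy+dh\wedge d(z^3)+dH\wedge d(c_1z+c_2z^2).
\]
By \eqref{eq:var}, every variation of $(H,C_0,\tau)$ satisfies
\begin{equation}\label{eq:ann}
\int_0^\tau\mu(\delta q,\dot q)\,dt+\eta(\delta q(\tau))=0 .
\end{equation}
The segment of the $y$-axis does not contribute, since $\delta q$ is parallel to $\dot q$ there.

First, vary $C_0$ in a direction $\delta C\in\Pol_k$. Only $z^3$ changes, by $g(t)=\int_0^t\delta C$. Equation \eqref{eq:ann} reads $-\int_0^\tau h'g\,dt+\eta_3g(\tau)=0$. The functions $g$ form a space of dimension $n+1>\dim(\Pol_{\le60})$. By Lemma~\ref{lem:short}, $\eta_3=0$ and $h$ is constant on the oval, so $h\in\R+\R H$. By Lemma~\ref{lem:K},
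\[
\mu=c_0\widetilde C\,dx\wedge dy+dH\wedge d(c_1z+c_2z^2+c_3z^3).
\]
Next, varying $\tau$ gives $\eta_2=0$. Finally, vary $H$ in a direction $g\in\Pol_{60}$. Then $dH(\delta q)=-g$ along the spiral, where also $dx\wedge dy=dH\wedge dt$. So \eqref{eq:ann} becomes
\[
\int_0^\tau\big(c_0\widetilde C+c_1z'+c_2(z^2)'+c_3C\big)\,g\,dt+\eta_1g(\tau)=0 .
\]
The four functions in parentheses have the same span as $z',(z^2)',C_0,C_1$, whose orders at $0$ are $-\frac13,\frac13,1,5n+3$. So they are linearly independent. Since $\dim(\Pol_{60})=5$, Lemma~\ref{lem:short} gives $c_0=\dots=c_3=\eta_1=0$. The covector is zero, and the proof is complete.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
For $d\le2$, apply Theorem~\ref{thm:A} to the ideal $\g'$. For $d\ge3$, take $n\ge r$ above, and enlarge $\F$ by $r-d$ forms $D\,dx\wedge dy$, where the $D$ are distinct monomials of weight $k+2$. Their derivatives lie in $\F$, so Step~1 gives a metabelian central extension of $G$. Multiply it by $\R^{d-3}$, and take as polarization the preimage of $V$. The rank is $r$ and the abelianization has dimension $d$. The kernel of the projection to $G$ is connected, central and horizontal. Therefore the abnormal set contains the preimage of $\abn(G,V)$.
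\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
The notation of the previous subsection is no longer in use. Let $q=(x,y)\in\R^2$, and set
\[
\sigma=x\,dy-y\,dx,\qquad R=\prod_{j=1}^6(x-jy).
\]
For a $2\times2$ matrix $B$, we denote by $\partial_B$ the derivative along the linear vector field defined by $B$. A matrix with six eigenlines is scalar, so
\begin{equation}\label{eq:scalar}
\text{if $\partial_BR$ vanishes on $\{R=0\}$, then $B$ is scalar.}
\end{equation}
In particular, the four first derivatives of $xR$ and $yR$ are linearly independent. Indeed, a relation among them reads $\partial_BR+\mathrm{tr}(B)R=0$, and this forces $B=0$.

\medskip\noindent\textbf{Step 1: The group.}
Let $\Q_e$ be the space of forms of degree $e$ in $(x,y)$, and let
\[
\Q=\Q_0\oplus\dots\oplus\Q_{15}\oplus R\Q_{10}.
\]
Define a $\Q^*$-valued $1$-form $\beta$ by $\beta(D)=D\sigma/(e+2)$ for $D$ of degree $e$, so that $d\beta(D)=D\,dx\wedge dy$. For $A\in\Q^*$, set $\zeta(A)=9\,(A(xR),A(yR))\in\R^2$. On $\mathcal N=\R^2\times\Q^*\times\R$, with coordinates $(q,A,\Omega)$ and $\zeta=\zeta(A)$, consider the rank $2$ distribution
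\[
dA=\beta,\qquad d\Omega=\det(\zeta,d\zeta).
\]
Along it, $d\zeta=R(q)\,q\,\sigma$. For $a\in\Q^*$, set $Z_a=\partial_a+\det(\zeta,\zeta(a))\partial_\Omega$. The distribution is spanned by the fields $X_i=\partial_i+Z_{\beta(\partial_i)}$, $i=1,2$. They are homogeneous of degree $-1$ when $q$, $A(D)$ and $\Omega$ have weights $1$, $\deg(D)+2$ and $18$. So they generate a stratified Lie algebra $\g$ of step at most $18$.

Write $a_q(D)=a(D(q+\cdot))$. By induction, every element of $\g'$ has the form $Z_{a_q}+f(q)\partial_\Omega$, with $a\in\Q^*$ and $f$ a polynomial. Let $\pi\colon\g'\to\Q^*$ send this element to $a$. It maps $\ad_{X_1}^i\ad_{X_2}^j[X_1,X_2]$ to the functional $D\mapsto\partial_x^i\partial_y^jD(0)$. Hence $\pi$ is onto and the step is $18$. The bracket of two elements of $\g'$ with images $a$ and $b$ is $f_{a,b}\,\partial_\Omega$, where
\[
f_{a,b}(q)=162\,(a_q\otimes b_q)(\mathcal K),\qquad\mathcal K=xR\otimes yR-yR\otimes xR .
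\]
Thus $\g''=[\g',\g']$ is central in $\g'$ and contains $\partial_\Omega$.

We also have $\ker(\pi)=\g''$. Indeed, $\pi$ is graded, and the brackets $\ad_{X_1}^i\ad_{X_2}^j[X_1,X_2]$ span $\g'$ modulo $\g''$. Those with $i+j\le15$ have independent images, while in the last layer the kernel is $\R\partial_\Omega$.

The simply connected group $G$ of $\g$ acts on $\mathcal N$ on the right. The orbit map of the origin is a submersion that preserves horizontality. Through it, we regard $q,A,\zeta,\Omega$ as functions on $G$. For $Y\in\g'$, we have $A(\exp Y)=\pi(Y)$. The set $N=\{q=0,\ \zeta=0\}$ is the connected subgroup with Lie algebra $\pi^{-1}(\ker\zeta)$.

\medskip\noindent\textbf{Step 2: A family of abnormal curves.}
For $\chi\in\Q_{10}$, set
\[
P_\chi=R(q)\big(\chi(q)-\det(\zeta,q)\big),\qquad S=18A(R\chi)-\Omega .
\]
Then $dS=P_\chi\sigma$ along horizontal curves. The $1$-form
\[
\vartheta=dS-\det(\zeta,d\zeta)-R\big(\chi-2\det(\zeta,q)\big)\sigma
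\]
is nowhere zero, annihilates the distribution, and satisfies
\[
d\vartheta=-2(d\zeta_1-xR\sigma)\wedge(d\zeta_2-yR\sigma)-18P_\chi\,dx\wedge dy .
\]
Hence every variation $\delta$ through horizontal curves of $\mathcal N$ satisfies
\begin{equation}\label{eq:var2}
\vartheta(\delta(1))-\vartheta(\delta(0))=18\int P_\chi\det(\delta q,dq).
\end{equation}
A \emph{$\chi$-curve} is an absolutely continuous curve $(q,\zeta)$ in $\{P_\chi=0\}\subseteq\R^4$ such that $d\zeta=Rq\sigma$. By \eqref{eq:var2}, the $\chi$-curves starting at the origin lift to abnormal curves of $G$.

For a horizontal curve from the identity to $g\in G$, set
\[
J_\chi(g)=\Big(\int P_\chi\,dx,\ \int P_\chi\,dy,\ \int P_\chi\,\sigma\Big).
\]
This is a smooth function of $g$ alone. The last component is $S(g)$. For the first two, apply \eqref{eq:var2} to the variation that keeps the control and moves the initial point to $(\varepsilon v,0,0)$. Then $\delta q\equiv v$, and the left-hand side depends only on $g$ and $v$. Since $P_\chi$ is a function of $(q,\zeta)$, we have
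\begin{equation}\label{eq:add}
J_\chi(g_0g)=J_\chi(g_0)+J_\chi(g)\qquad\text{for }g_0\in N,\ g\in G.
\end{equation}

Let $\Gamma_\chi\subseteq N$ be the set of end-points of the lifts of closed $\chi$-curves based at the origin. It is a subgroup invariant under dilations, so it is arcwise connected. By Yamabe's theorem \cite{Yam}, it is a connected Lie subgroup. Its Lie algebra $\h$ is graded.

\medskip\noindent\textbf{Step 3: Infinitely many loops.}

\begin{lemma}\label{lem:chatter}
There is a non-empty open set $\mathcal U\subseteq\Q_{10}$ such that, for every $\chi\in\mathcal U$:
\begin{enumerate}
\item[(i)] every point of $\{P_\chi=0\}\subseteq\R^4$ is joined to the origin by a $\chi$-curve;
\item[(ii)] $\pi(\h)=\ker\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\chi=\chi_1/\varepsilon$, where $\chi_1$ ranges in a compact ball of positive definite forms. We show that (i) and (ii) hold for small $\varepsilon>0$, uniformly in $\chi_1$. Let $Q=R/\chi_1$ and $\nu=(\cos\theta,\sin\theta)$. In formulas involving $\theta$, homogeneous functions are evaluated at $\nu$. Let $0<\theta_0<\dots<\theta_5<\pi$ and $\theta_6=\theta_0+\pi$ be consecutive zeros of $R(\nu)$.

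Every solution of the linear equation
\[
\frac{d\zeta}{d\theta}=\varepsilon Q\det(\zeta,\nu)\,\nu
\]
gives a $\chi$-curve, by setting $q=\varrho\nu$ with $\varrho\in\R$ and $\varrho^9=\varepsilon\det(\zeta,\nu)/\chi_1$. Motion along the lines of $\{R=0\}$, with $\zeta$ constant, also gives $\chi$-curves. In this way, every point of $\{P_\chi=0\}$ is joined to a point with $q=0$.

Going out along one line, crossing the sector $[\theta_{i-1},\theta_i]$ and returning along the next line, we join $(0,\zeta)$ to $(0,T_i\zeta)$. Here $T_i\in SL_2(\R)$ and
\[
T_i=\mathrm{Id}+\varepsilon L_i+O(\varepsilon^2),\qquad L_i\zeta=\int_{\theta_{i-1}}^{\theta_i}Q\det(\zeta,\nu)\,\nu\,d\theta,\qquad1\le i\le6 .
\]
The planar loop has length $O(|\zeta|^{1/9})$. Indeed, $\varrho^9$ lies in a finite-dimensional space of analytic functions, so it has boundedly many monotonicity intervals.

The $L_i$ span $\mathfrak{sl}_2$. Otherwise, a non-zero quadratic form would have zero integral against $Q$ on each of the six arcs, and hence six zeros. By compactness, there is $c>0$ such that, for small $\varepsilon$ and every $\zeta$, one of the maps $T_i^{\pm1}$ satisfies
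\[
|T_i^{\pm1}\zeta|\le(1-c\varepsilon)|\zeta| .
\]
Iterate, always choosing the first such map. The lengths of the loops are bounded by a geometric sequence, and $\zeta\to0$. This proves (i).

Suppose that (ii) fails along a sequence $\varepsilon\to0$. Then $\pi(\h)$ annihilates a homogeneous $D\in\Q$ of unit norm, orthogonal to $xR$ and $yR$ for a fixed scalar product. We may assume that the degree $e$ of $D$ is fixed, and that $D$ and $\chi_1$ converge. Put $s=(e+2)/9\in(0,2]$, and write $t^s=(t^{1/9})^{e+2}$ for $t\in\R$. By the assumption on $D$, the quantity
\[
F_\varepsilon(\zeta)=\varepsilon^{1-s}\int D\sigma,
\]
computed along a $\chi$-curve from the origin to $(0,\zeta)$, does not depend on the curve. It is positively homogeneous of degree $s$. The curves constructed above show that it is Borel, and that
\[
|F_\varepsilon(\zeta)|\le C\varepsilon\sum_{j\ge0}(1-c\varepsilon)^{js}|\zeta|^s\le C'|\zeta|^s .
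\]
From now on, $D$ and $\chi_1$ denote the limits. Locally uniformly in $\zeta$,
\[
\frac{F_\varepsilon(T_i\zeta)-F_\varepsilon(\zeta)}\varepsilon\longrightarrow I_i(\zeta)=\int_{\theta_{i-1}}^{\theta_i}\Big(\frac{\det(\zeta,\nu)}{\chi_1}\Big)^sD\,d\theta .
\]
A weak-$*$ limit point $F\in L^\infty_{\mathrm{loc}}$ of $F_\varepsilon$ is thus homogeneous of degree $s$. Since the $T_i$ preserve area, it satisfies $\partial_{L_i}F=I_i$ in the sense of distributions. We show that $D\in\mathrm{span}\{xR,yR\}$, which is a contradiction.

\smallskip\noindent\emph{Case 1: $s\notin\{1,2\}$.}
Take a non-trivial relation $\sum_{i=1}^4b_iL_i=0$. Then $\sum_{i=1}^4b_iI_i\equiv0$. Set $\zeta=(1,t)$ and expand in powers of $t$. No binomial coefficient $\binom sj$ vanishes. So the function on $[\theta_0,\theta_4]$ that equals $b_i(\sin\theta/\chi_1)^sD$ on the $i$-th arc is orthogonal to all powers of $\cot\theta$. It is therefore zero, and $D=0$.

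\smallskip
In the remaining cases, the $I_i$ are forms of degree $s$, and hence so is $\partial_BF$ for every $B\in\mathfrak{sl}_2$. The Casimir operator
\[
(\zeta_1\partial_1-\zeta_2\partial_2)^2+2(\zeta_1\partial_2)(\zeta_2\partial_1)+2(\zeta_2\partial_1)(\zeta_1\partial_2)
\]
multiplies $F$ by $s(s+2)$. So $F$ is itself a form of degree $s$. We use the Chebyshev property: on an arc of length less than $\pi$, a continuous function orthogonal to all forms of degree $s$ has at least $s+1$ interior zeros.

\smallskip\noindent\emph{Case 2: $s=1$.}
The equations $\partial_{L_i}F=I_i$ say that $(D-RF)/\chi_1$ is orthogonal to the linear forms on each arc. So the form $D-RF$, of degree $7$, vanishes on $12$ lines. Hence $D=RF$.

\smallskip\noindent\emph{Case 3: $s=2$.}
Write $F(\zeta)=\det(\zeta,B\zeta)$ with $B\in\mathfrak{sl}_2$. For fixed $\zeta$, set $f(q)=\det(\zeta,q)^2$. Then $dF_\zeta(\nu)=2\det(\zeta,B\nu)$, and
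\[
\partial_{L_i}F(\zeta)=\int_{\theta_{i-1}}^{\theta_i}Q\,\partial_Bf\,d\theta=-\int_{\theta_{i-1}}^{\theta_i}f\,\partial_BQ\,d\theta .
\]
For the last equality, note that $Qf$ is homogeneous of degree $-2$. Hence $\partial_B(Qf)\,\sigma=d\big(Qf\det(q,Bq)\big)$, and $Q$ vanishes at the ends of the arc. It follows that the form
\[
D+\chi_1\partial_BR-R\,\partial_B\chi_1,
\]
divided by $\chi_1^2$, is orthogonal to the quadratic forms on each arc. This form has degree $16$ and vanishes on $18$ lines, so it is zero. As $D\in R\Q_{10}$, the polynomial $\partial_BR$ vanishes on $\{R=0\}$. By \eqref{eq:scalar}, $B=0$, and so $D=0$.
\end{proof}

\noindent\textbf{Step 4: The reachable set.}

\begin{lemma}\label{lem:reach}
If $\chi\in\mathcal U$, $P_\chi(g)=0$ and $J_\chi(g)=0$, then $g\in\abn(G,V)$.
\end{lemma}

\begin{proof}
By \eqref{eq:add}, the map $J_\chi\colon N\to\R^3$ is a homomorphism, and it vanishes on $\Gamma_\chi$. For $f\partial_\Omega\in\g''$, formula \eqref{eq:var2} shows that $J_\chi(\exp(f\partial_\Omega))$ is the $1$-jet of $f$ at $0$, up to a linear isomorphism. The tensor $\mathcal K$ and its two first derivatives under simultaneous translation of both factors are linearly independent. So all $1$-jets occur, and the kernel of $J_\chi$ in $N$ is connected of codimension $3$.

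We claim that $\Gamma_\chi$ is this kernel. By Lemma~\ref{lem:chatter}(ii), $\h+\g''$ is the Lie algebra of $N$, and $\h$ contains $f_{a,b}\partial_\Omega$ for all $a,b\in\ker\zeta$. It suffices to show that the span of these elements, which is graded, agrees with $\g''$ in each polynomial degree $p\ge2$.

Let $\Lambda$ be a form of degree $p$ such that $\Lambda(\partial)f_{a,b}(0)=0$ for all $a,b\in\ker\zeta$. Then
\[
\Lambda(\partial\otimes1+1\otimes\partial)\mathcal K\in E\otimes\Q+\Q\otimes E,\qquad E=\mathrm{span}\{xR,yR\}\subseteq\Q_7 .
\]
So the components of this tensor of bidegree $(7-i,7-j)$, with $i,j\ge1$, vanish. Let $\Lambda_1,\Lambda_2$ be the partial derivatives of $\Lambda$. The component with $i=1$ is
\[
\sum_{l=1}^2\Big(\partial_l(xR)\otimes\Lambda_l(\partial)(yR)-\partial_l(yR)\otimes\Lambda_l(\partial)(xR)\Big).
\]
Its four left factors are linearly independent, so each $\Lambda_l(\partial)$ annihilates $E$. By Euler's identity, so does $\Lambda(\partial)$. Thus the components with $i=0$ or $j=0$ vanish too, and $\Lambda(\partial)f_{a,b}(0)=0$ for all $a,b\in\Q^*$. This proves the claim.

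By Lemma~\ref{lem:chatter}(i), the lift of some $\chi$-curve from the origin ends at a point $g_1$ with the same $(q,\zeta)$ as $g$. Then $gg_1^{-1}\in N$, and $J_\chi(gg_1^{-1})=0$ by \eqref{eq:add}. So $g\in\Gamma_\chi g_1$ is the end-point of the lift of a $\chi$-curve.
\end{proof}

\noindent\textbf{Step 5: Moving the covector.}
For fixed $g$, the map $\chi\mapsto(P_\chi(g),J_\chi(g))\in\R^4$ is affine, with linear part
\begin{equation}\label{eq:lin}
\psi\mapsto\Big((R\psi)(q(g)),\ \int R\psi\,dx,\ \int R\psi\,dy,\ \int R\psi\,\sigma\Big).
\end{equation}
Fix $\chi\in\mathcal U$ and pairwise non-proportional points $q_1,q_2,q_3$ outside $\{R=0\}$. Let $a\in\ker\zeta$ be the evaluation at $q_2$ on $\Q_{15}$, the evaluation at $q_3$ on $R\Q_{10}$, and zero in lower degrees. By Lemma~\ref{lem:chatter}, the lift of some $\chi$-curve from the origin ends at a point $g_1$ with $q(g_1)=q_1$, and for every $t$ there is $g_0\in\Gamma_\chi$ with $A(g_0)=ta$. The point $g=g_0g_1$ satisfies $P_\chi(g)=0$ and $J_\chi(g)=0$.

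Divide the last three components of \eqref{eq:lin} by $t$, and let $t\to\infty$. By Stokes' theorem, the limit is
\[
\psi\mapsto\big((R\psi)(q_1),\ -\partial_y(R\psi)(q_2),\ \partial_x(R\psi)(q_2),\ 18(R\psi)(q_3)\big),
\]
which maps $\Q_{10}$ onto $\R^4$ by Hermite interpolation. So \eqref{eq:lin} is onto for large $t$. By the implicit function theorem, for every $g'$ near $g$ there is $\chi'\in\mathcal U$ such that $P_{\chi'}(g')=0$ and $J_{\chi'}(g')=0$. By Lemma~\ref{lem:reach}, a neighborhood of $g$ is contained in $\abn(G,V)$.\qed

\end{document}
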